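\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,mathtools,mathrsfs}
\def\Z{{\bf Z}}\def\C{{\bf C}}\def\Q{{\bf Q}}\def\R{{\bf R}}\def\P{{\bf P}}
\def\cA{\mathscr{A}}\def\cE{\mathscr{E}}\def\cF{\mathscr{F}}\def\cK{\mathscr{K}}
\def\cO{\mathscr{O}}\def\cU{\mathscr{U}}\def\cX{\mathscr{X}}\def\cZ{\mathscr{Z}}
\def\hk{hyper-K\"ahler}
\def\ct{\mathbin{\lrcorner}}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Fix}{Fix}\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\at}{at}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\rk}{rk}
\newtheorem{lemm}{Lemma}[section]
\newtheorem{theo}[lemm]{Theorem}
\newtheorem{coro}[lemm]{Corollary}
\newtheorem{prop}[lemm]{Proposition}

\begin{document}
\title[Lagrangian covering families]{Lagrangian covering families on \hk\ manifolds with an antisymplectic involution}
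\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every \hk\ manifold of K$3^{[n]}$-type with an antisymplectic involution is covered by Lagrangian subvarieties, as conjectured by O'Grady, and is surface decomposable in the sense of Voisin. This gives locally complete families with both properties in every dimension. The main construction enlarges the fixed locus, one dimension at a time, along the characteristic foliation of a theta divisor.
\end{abstract}

\maketitle

\section{Introduction}

Antisymplectic involutions are one of the few sources of Lagrangian subvarieties in \hk\ manifolds of Picard rank one. Their fixed loci need not move: Rizzo proved in \cite{Riz25} that the fixed threefold of an EPW cube is rigid. O'Grady has conjectured that every projective \hk\ manifold is nevertheless covered by a family of Lagrangian subvarieties (see \cite[Conjecture~1.10]{GLZ22}). Producing such families is one of the two motivations that Flapan--Macr\`i--O'Grady--Sacc\`a give in \cite{FMOS22} for studying fixed loci. This paper has two aims:
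\begin{itemize}
\item give a method that turns a single Lagrangian subvariety into a covering family;
\item prove O'Grady's conjecture, in a stronger form proposed by Voisin, for all manifolds of K$3^{[n]}$-type with an antisymplectic involution.
\end{itemize}

The stronger form is the following \cite[Definition~0.2]{Voi18}. A projective \hk\ manifold $(X,\sigma)$ of dimension $2n$ is \emph{surface decomposable} if there are smooth projective surfaces $\Sigma_i$ with holomorphic $2$-forms $\sigma_i$, and generically finite surjective morphisms
$$
X\xleftarrow{\ \phi\ }\Gamma\xrightarrow{\ \psi\ }\Sigma_1\times\dots\times\Sigma_n
\qquad\text{with}\qquad \phi^*\sigma=\psi^*(\sigma_1+\dots+\sigma_n).
$$
Products of moving curves in the $\Sigma_i$ then give a Lagrangian covering family. More generally, $X$ has mobile algebraically coisotropic subvarieties of every codimension at most $n$ \cite[Proposition~0.8]{Voi18}.

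\begin{theo}\label{thm:main}
Every \hk\ manifold of K$3^{[n]}$-type that has an antisymplectic involution is surface decomposable. In particular, it is covered by a family of Lagrangian subvarieties.
\end{theo}

Voisin found surface decompositions for several explicit families, among them Fano varieties of lines, double EPW sextics and Lehn--Lehn--Sorger--van Straten eightfolds \cite{Voi18}. Feyzbakhsh--Guo--Liu--Zhang constructed a Lagrangian covering family on EPW cubes \cite{FGLZ25}. For moduli spaces on (twisted) K3 surfaces, which have Picard rank at least two, both properties follow from \cite{SYZ20,CLZZ24}. All the examples of Picard rank one that we know in the literature have dimension at most $8$.

The new content of Theorem~\ref{thm:main} concerns involutions whose invariant lattice has rank one. They form two infinite series of locally complete families. The first is the series of \cite{FMOS22}, which occurs in every dimension.

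\begin{theo}\label{thm:two}
Every manifold of K$3^{[n]}$-type with an ample class of square $2$ is surface decomposable.
\end{theo}

To describe the second, recall that $H^2(X,\Z)$ is the orthogonal complement of a vector $v$ of square $2n-2$ in Markman's even unimodular lattice $\widetilde\Lambda_X$ of signature $(4,20)$ \cite[Section~9]{Mar11}.

\begin{theo}\label{thm:GM}
Let $(X,h)$ be a polarized manifold of K$3^{[n]}$-type such that the saturation of $\Z h+\Z v$ in $\widetilde\Lambda_X$ is $\langle2\rangle\oplus\langle2\rangle$. Then $X$ is surface decomposable.
\end{theo}

These are the families attached to Gushel--Mukai fourfolds in \cite{PPZ22}. They have $n=a^2+b^2+1$ with $a,b$ coprime, and $n=3$ gives EPW cubes.

To prove Theorem~\ref{thm:two}, we attach to a very general $X$ a fourfold $Y$ of K$3^{[2]}$-type and a divisor $\Theta\subset X\times Y$ whose characteristic foliation has algebraic leaves. We follow these leaves, starting on a Lagrangian surface of $Y$ and stopping on a uniruled divisor of $Y$. This enlarges a subvariety of $X$ by one dimension, at the cost of one new surface. Starting from the fixed locus, we reach $X$ in $n$ steps.

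We construct $\Theta$ from the degeneration of \cite{FMOS22}, by deforming the underlying K3 surface in a noncommutative direction. Theta divisors between moduli spaces with orthogonal Mukai vectors were used by O'Grady to study classes of square $2$ \cite{OG05}. The link between deformations of moduli spaces and noncommutative K3 surfaces is developed by Markman--Mehrotra \cite{MM15}. For Theorem~\ref{thm:GM}, we use the same kind of divisor inside a Kuznetsov component. The idea of an induction along extensions comes from the work of Shen--Yin--Zhao on K3 surfaces \cite{SYZ20}.

Our method needs a Lagrangian subvariety to start from, and we do not prove O'Grady's conjecture for all polarizations. We also do not claim that our covering families contain a multiple of the fixed locus.

\subsection*{Structure of the paper}
Section~\ref{sec:dec} collects general facts on surface decompositions. In Section~\ref{sec:unir}, we construct uniruled divisors in fourfolds of K$3^{[2]}$-type. In Section~\ref{sec:theta}, we use them to enlarge Lagrangian subvarieties. Theorems~\ref{thm:two}, \ref{thm:GM} and~\ref{thm:main} are proved in Sections~\ref{sec:def}, \ref{sec:GM} and~\ref{sec:inv}, respectively.

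\section{Surface decompositions}\label{sec:dec}

We assume $n\ge2$ throughout. Fix a countable algebraically closed field $\Bbbk\subset\C$ over which all moduli spaces of polarized manifolds of K$3^{[n]}$-type, their period maps and their Heegner divisors are defined. A polarized manifold is \emph{generic} if its moduli point is generic over $\Bbbk$. It then has Picard rank one. Generic members of the same component are conjugate under $\mathrm{Aut}(\C/\Bbbk)$, so an algebraic property that holds for one of them holds for all.

\subsection{The length of a $2$-form}
We omit pullbacks of forms from the notation. A $2$-form $\sigma$ on an irreducible variety $Z$ has \emph{length at most $k$} if $\sigma=\sigma_1+\dots+\sigma_k$ on some variety $\Gamma$ dominating $Z$, where each $\sigma_i$ is pulled back from a holomorphic form on a smooth projective surface $\Sigma_i$.

A projective \hk\ manifold of dimension $2n$ is surface decomposable if and only if its symplectic form has length at most $n$. Indeed, we can cut $\Gamma$ down to dimension $2n$, and then $\sigma^n\ne0$ forces $\Gamma$ to dominate $\prod\Sigma_i$. We take this condition as the definition for possibly nonproper symplectic varieties and algebraic spaces. It is a birational invariant.

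Let $Z$ be a subvariety of a projective \hk\ manifold $(X,\sigma)$ of dimension $2n$, and suppose that $\sigma|_Z$ has length at most $k$. The same is true on every subvariety of $Z$, since we may take $\Gamma$ smooth and projective and all maps regular. Moreover, $\sigma|_Z$ has rank at most $2k$, so
\begin{equation}\label{eq:dim}
\dim Z\le n+k.
\end{equation}
Lagrangian subvarieties have length $0$. A uniruled divisor in a fourfold is dominated by some $\P^1\times\Sigma$, hence has length at most $1$.

\subsection{Lagrangian correspondences}

\begin{lemm}\label{lemm:cut}
Let $(M,\sigma)$ be symplectic of dimension $2d$. Let $\Gamma$ be an irreducible variety of dimension $d+r$ with a map to $M\times\Sigma_1\times\dots\times\Sigma_r$ that is generically finite onto its image and dominates $M$. Suppose that $\sigma=\sum\sigma_i$ on $\Gamma$, where $\sigma_i$ is a nonzero holomorphic $2$-form on $\Sigma_i$. Then $M$ is surface decomposable.
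\end{lemm}

\begin{proof}
We lower $r$ until it equals $d$. If $r>d$, the fibers of $\Gamma\to M$ have positive dimension, and we may assume that the map to $\Sigma_r$ is nonconstant along them. At a general point, let $N$ be the kernel of the differential of $\Gamma\to M\times\prod_{i<r}\Sigma_i$. It injects into the tangent space of $\Sigma_r$, and $\sigma_r=\sigma-\sum_{i<r}\sigma_i$ vanishes on it. Hence $\dim N\le1$.

Choose a rational function on $\Sigma_r$ whose differential at this point is injective on $N$ and nonzero along the fiber of $\Gamma\to M$. Its level set through the point has dimension $d+r-1$, dominates $M$, and is generically immersed in $M\times\prod_{i<r}\Sigma_i$. The form $\sigma_r$ vanishes on it.
\end{proof}

\begin{coro}\label{coro:three}
Let $(M_j,\sigma_{M_j})$, for $j=1,2,3$, be symplectic of dimension $2d_j$. Let $\Gamma\subset M_1\times M_2\times M_3$ be an irreducible locally closed subvariety of dimension $d_1+d_2+d_3$ that dominates each factor, and on which $\sigma_{M_1}+\sigma_{M_2}=\sigma_{M_3}$. If two of the $M_j$ are surface decomposable, so is the third.
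\end{coro}

\begin{proof}
Pull the two decompositions back to a generically finite cover of $\Gamma$ and apply Lemma~\ref{lemm:cut} to the remaining factor.
\end{proof}

\subsection{Specialization}

\begin{lemm}\label{lemm:spec}
If a generic member of a component of the polarized moduli space is surface decomposable, so is every member.
\end{lemm}

\begin{proof}
Let $X$ be any member. It is the special fiber of a smooth projective family $\cX$ over a pointed curve that also passes through a generic point. Let $\sigma$ be a relative symplectic form near $X$. After a finite base change, the generic fiber $\cX_K$ has a decomposition $(\Gamma,\phi,\psi,\Sigma_i,\sigma_i)$. Restricting to $\psi^{-1}(\Sigma_i\times\{\mathrm{point}\})$ and taking traces, we see that $\sigma_i=Z_i^*\sigma$ for a $2$-dimensional $\Q$-cycle $Z_i$ on $\Sigma_i\times\cX_K$.

Extend the valuation defined by the divisor $X\subset\cX$ to $K(\Gamma)$. Its residue field is that of a variety $\Gamma_0$ generically finite over $X$. After a further base change, it takes the value $1$ on a uniformizer of the curve. Its restriction to $K(\Sigma_i)$ has residue field of transcendence degree $2$ over $\C$, because the relative transcendence degree of residue fields cannot exceed that of the fields. This restriction is therefore given by a reduced component $\Sigma_{i,0}$ of the special fiber of a model of $\Sigma_i$.

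Over the locus where this model is smooth over the curve, the closure of $Z_i$ acts on relative forms, compatibly with restriction to fibers. So $\sigma_i$ is regular at the generic point of $\Sigma_{i,0}$, and its restriction is the image of $\sigma|_X$ under an algebraic correspondence. It is therefore holomorphic on a smooth projective model of $\Sigma_{i,0}$. Restricting $\sigma=\sum\sigma_i$ to $\Gamma_0$ proves the lemma.
\end{proof}

\section{Uniruled divisors in fourfolds of K$3^{[2]}$-type}\label{sec:unir}

We need a Lagrangian surface and a uniruled divisor that meet in general position.

\begin{prop}\label{prop:cross}
Let $(Y,h)$ be a generic polarized fourfold of K$3^{[2]}$-type, let $F\subset Y$ be a divisor, and let $\varphi$ be a nonconstant rational function on $Y$. There is a point $y\notin F$ at which $\varphi$ is regular, together with smooth branches at $y$ of a Lagrangian surface $L$ and of a uniruled divisor $D$, such that these branches are transverse and $d\varphi\neq0$ on $T_y(L\cap D)$.
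\end{prop}

By \cite{GHS10}, $(Y,h)$ is a deformation of $(Y_0,h_0)$, where $Y_0=S^{[2]}$ for a very general polarized K3 surface $(S,H)$, and $h_0$ is $H$ or $2H-\delta$. Every system $|kH|$ contains an integral nodal rational curve, and $|H|$ contains a one-dimensional family of nodal curves of geometric genus one \cite{Che99,CGL22}.

The next lemma uses the deformation argument of Ran \cite{Ran95}, as applied in \cite{CMP24}. Attaching curves to adjust the homology class is also used in \cite{MP23}.

\begin{lemm}\label{lemm:comb}
Let $C,C'\subset S$ be distinct integral nodal rational curves of large degree, and let $p=z+z'$, with $(z,z')\in C\times C'$ general. The germ at $p$ of the divisor $D_C=C+S$, with its fibration by the arcs $C+\{\mathrm{point}\}$, deforms over $\Def(Y_0,h_0)$ to smooth hypersurface germs fibered by arcs of rational curves.
\end{lemm}

\begin{proof}
Let $C\in|kH|$. The curve $\ell=C+z'$ is an immersed $\P^1$ with normal bundle $\cO^{\oplus2}\oplus\cO(-2)$. Viewing $H_2(Y_0)$ inside $H^2(Y_0,\Q)$, its class is $kH$. We construct a genus $0$ stable map containing $\ell$, of class $kh_0$, whose space of first-order deformations is $H^0(N_\ell)=\C^2$. If $h_0=H$, we take $\ell$ itself.

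Suppose that $h_0=2H-\delta$. The point $z'$ lies on a general member $E$ of the family of genus one curves. The normalization $\widetilde E$ has trivial normal bundle, so the normalized family maps to $S$ by a morphism that is \'etale along $\widetilde E$. In particular, $E$ meets $C$ transversely in $kH^2\ge2k$ points $z_j$.

The pencils $|z_j+z'|$ on $\widetilde E$ are distinct. Since $k$ is large, we can choose $k$ of them that do not contain the preimage of a node of $E$. They define rational curves $\ell_j\subset Y_0$ meeting $\ell$. A pencil of degree two on $\widetilde E$ has four ramification points, so $\ell_j$ has class $H-\delta$. The comb $\ell\cup\ell_1\cup\dots\cup\ell_k$ therefore has class $kh_0$.

Each $\ell_j$ is a fiber of a $\P^1$-bundle, the relative symmetric square of the genus one family, which is immersed in $Y_0$ along $\ell_j$. Thus $N_{\ell_j}=\cO^{\oplus2}\oplus\cO(-2)$. Since $C$ is transverse to $E$, the curve $\ell$ is transverse to this immersed divisor. A first-order smoothing of the node $\ell\cap\ell_j$ would then give a nonzero section of $\cO(-2)\otimes\cO(1)$ on $\ell_j$, which is impossible. By the same transversality, each first-order deformation of $\ell$ is matched by exactly one of $\ell_j$. So the comb has the required property.

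At this stable map, the relative moduli space over the $21$-dimensional space $\Def(Y_0)$ has dimension at least $21+1$. It lies set-theoretically over the smooth $20$-dimensional space $\Def(Y_0,h_0)$, and its fiber has a $2$-dimensional tangent space. Its reduction is therefore smooth of relative dimension $2$ over $\Def(Y_0,h_0)$. The evaluation map near $p$ gives the required germs.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cross}]
We may assume that $F=\{s_0=0\}$ and $\varphi=s_1/s_2$, with $s_0,s_1,s_2\in H^0(Y,mh)$ for some $m$. For fixed $m$, the assertion for all such sections is an algebraic property of $(Y,h)$. So it suffices to prove it on all fibers near $0$ of the family over $\Def(Y_0,h_0)$.

Suppose that it fails on a sequence of fibers tending to $Y_0$. After passing to a subsequence, the lines $\langle s_0\rangle$ and the planes $\langle s_1,s_2\rangle$ converge to a line and a plane in $H^0(Y_0,mh_0)$. We keep the same notation for the limits.

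Choose distinct nodal rational curves $C_i\in|k_iH|$, for $i=1,2$, with $k_i>2m$ large. Sections of $mh_0$ are sections of $mH\boxtimes mH$ or of $2mH\boxtimes2mH$ on $S\times S$, and these restrict injectively to $C_1\times C_2$. At a general point $p=z_1+z_2$ of $C_1\times C_2$, we thus have $s_0s_2\neq0$, and $d(s_1/s_2)$ is nonzero along one of the two factors, say along $C_1+z_2$.

Take $D=D_{C_2}$ and $L=C_1+c$, where $c$ is an arc through $z_2$ transverse to $C_2$. These germs are transverse and meet along $C_1+z_2$. By Lemma~\ref{lemm:comb}, the germs $D_{C_1}$ and $D_{C_2}$ deform to the fibers of our sequence. We deform $L$ by taking the rulings of the first one over an algebraic curve with nearby tangent direction. This gives a branch of a ruled, hence Lagrangian, surface. All the required conditions are open, a contradiction.
\end{proof}

\section{Enlarging a Lagrangian subvariety}\label{sec:theta}

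Let $(X,h_X)$ be a polarized \hk\ manifold of dimension $2n$, and let $(Y,h_Y)$ be a generic polarized fourfold of K$3^{[2]}$-type, so that $\Pic(Y)=\Z h_Y$. Fix a symplectic form $\omega=\sigma_X+\sigma_Y$ on $X\times Y$, and a section $\theta$ of $h_X\boxtimes h_Y$ whose zero divisor $\Theta$ is integral. It defines a rational map
$$
\vartheta\colon X\dashrightarrow|h_Y|,\qquad x\longmapsto\Theta_x.
$$
Near a smooth point of $\Theta$, we write $(V_X,V_Y)$ for the Hamiltonian vector field of a local equation of $\Theta$, and $\Phi_t$ for its flow. The orbits of $\Phi_t$ in $\Theta$ are the leaves of the characteristic foliation.

\begin{theo}\label{thm:grow}
Assume the following.
\begin{enumerate}
\item[\rm(a)] There is an algebraic subvariety $\cZ\subset\Theta\times\Theta$ on which the two pullbacks of $\omega$ agree, and which contains $(p,\Phi_t(p))$ for every smooth point $p\in\Theta$ and all small $t$.
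\item[\rm(b)] There is a Lagrangian subvariety $W\subset X$ such that $\vartheta$ is defined at a general point of $W$ and is generically finite on $W$.
\end{enumerate}
Then $X$ is surface decomposable.
\end{theo}

\begin{proof}
Let $Z\supset W$ be irreducible of dimension $n+k<2n$, and suppose that $\sigma_X|_Z$ has length at most $k$. We construct an irreducible $Z^+\supsetneq Z$ on which $\sigma_X$ has length at most $k+1$. By \eqref{eq:dim}, it has dimension $n+k+1$. Starting from $Z=W$, the theorem follows by induction.

\smallskip\noindent\emph{Step 1: the flow leaves $Z$.}
Let $w\in W$ be general. By Whitney's condition (a), every limit at $w$ of tangent spaces $T_xZ$ at smooth points contains $T_wW$. Hence every limit of their symplectic orthogonals $(T_xZ)^\perp$ lies in $T_wW$, where $d\vartheta$ is injective. It follows that $d\vartheta$ is injective on $(T_xZ)^\perp$ for general $x\in Z$.

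Take $0\ne u\in(T_xZ)^\perp$. The derivative $\partial_u\theta(x,\cdot)$ is not a multiple of $\theta(x,\cdot)$. The divisor $\Theta_x$ is integral, because $h_Y$ generates $\Pic(Y)$. So this derivative is nonzero at a general point $y\in\Theta_x$. At $(x,y)$, the divisor $\Theta$ is smooth and $\sigma_X(V_X,u)\ne0$, whence
\begin{equation}\label{eq:out}
V_X\notin T_xZ.
\end{equation}
Let $\Theta_Z$ be the unique component of $\Theta\cap(Z\times Y)$ that dominates $Z$. It has dimension $n+k+3$. Let $B\subsetneq\Theta_Z$ be a closed subset outside which $Z$ and $\Theta$ are smooth and \eqref{eq:out} holds.

\smallskip\noindent\emph{Step 2: choice of a base point.}
Since $\dim B\le n+k+2$, there is a divisor $F\subset Y$ outside which the fibers of $B\to Y$ have dimension less than $n+k-1$. Choose $x_1,x_2\in Z$ with $\vartheta(x_1)\ne\vartheta(x_2)$, and apply Proposition~\ref{prop:cross} to $F$ and $\varphi=\theta(x_1,\cdot)/\theta(x_2,\cdot)$. We obtain branches $L$ and $D$ that meet along an arc $\gamma$ disjoint from $F$. Let $\bar\gamma$ be the normalization of the algebraic curve containing $\gamma$.

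The zero divisor of $\theta$ on $Z\times\bar\gamma$ has a component $\Theta_\gamma$ that dominates both factors. Otherwise $\theta(x_1,\cdot)$ and $\theta(x_2,\cdot)$ would have the same divisor on $\bar\gamma$, and $\varphi$ would be constant on it. The fibers of $\Theta_\gamma\to\bar\gamma$ have dimension $n+k-1$, so $\Theta_\gamma$ maps into $\Theta_Z$ but not into $B$. Choose a general point $p_0$ of $\Theta_\gamma$ over $\gamma$. Then $p_0\notin B$, and near $p_0$ the set $\Theta\cap(Z\times\gamma)$ is the smooth germ of $\Theta_\gamma$.

\smallskip\noindent\emph{Step 3: flowing from $L$ to $D$.}
Consider the analytic germ at $(p_0,0)$ of
$$
Q=\{(p,t)\mid p\in\Theta\cap(Z\times L),\ \Phi_t(p)\in X\times D\}.
$$
It is defined by two equations in $Z\times L\times\C$, so any irreducible component $Q'$ has dimension at least $n+k+1$. On the other hand, $Q\cap\{t=0\}$ is the germ of $\Theta_\gamma$, which is irreducible of dimension $n+k$. Therefore $Q'$ contains this germ, and $t$ is not identically zero on $Q'$.

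Write $p=(x,y)$ and $\Phi_t(p)=(x',y')$. Let $Z^+$ be the Zariski closure of the image of $Q'$ under $x'$. It is irreducible, and it contains $Z$ because $\Theta_\gamma$ dominates $Z$. By \eqref{eq:out}, we have $x'\notin Z$ for small $t\neq0$, so $Z^+\ne Z$.

The Zariski closure of the image of $Q'$ in $\cZ$ dominates $Z^+$, and on it
$$
\sigma_X(x')=\sigma_X(x)+\sigma_Y(y)-\sigma_Y(y').
$$
Here $x$ lies in $Z$, the point $y$ lies in a Lagrangian surface, and $y'$ lies in a uniruled divisor. The three terms have lengths at most $k$, $0$ and $1$. Hence $\sigma_X|_{Z^+}$ has length at most $k+1$.
\end{proof}

\section{Polarizations of square $2$}\label{sec:def}

Polarized manifolds of K$3^{[n]}$-type with $q(h)=2$ form one irreducible family of divisibility $1$ and, when $4\mid n$, one of divisibility $2$ \cite[Section~1.3]{FMOS22}. We verify the hypotheses of Theorem~\ref{thm:grow} for a generic member of each.

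\subsection{The special fiber}\label{sec:special}
Let $(S,H)$ be a very general polarized K3 surface with $H^2=2n-2$. We define Mukai vectors $v,e$ and a stable spherical bundle $A$ as follows:
$$
\begin{array}{c|ccc}
\text{divisibility}&v&v(A)&e\\\hline
1&(0,H,0)&(1,0,1)&(1,0,-1)\\
2&(0,H,1-n)&(2,-H,\frac n2)&(2,-H,\frac n2-1)
\end{array}
$$
We have $e^2=2$ and $(v,e)=(v,v(A))=0$. Set $X_0=M_H(v)$ and $Y_0=M_H(e)$. Under the Mukai isomorphisms, $e$ defines a class $h_X$ of square $2$ on $X_0$, and $v$ defines a primitive class $h_Y$ of square $2n-2$ on the fourfold $Y_0$. We choose their signs so that they lie in the positive cones.

We use the following results of \cite[Sections~2 and~3]{FMOS22}.
\begin{itemize}
\item The support map $\pi\colon X_0\to|H|$ is a Lagrangian fibration. It carries an antisymplectic involution $\tau$, which acts as $-1$ on the smooth fibers for a suitable origin.
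\item The locus $\Delta=\{E\mid\Hom(A,E)\neq0\}$ is a divisor. With $f=\pi^*\cO(1)$, we have $h_X=\Delta+2f$ in the first case and $h_X=\Delta+f$ in the second.
\item On a birational \hk\ model of $X_0$, the class $h_X$ is nef and defines a divisorial contraction onto a variety $\bar X$. The involution $\tau$ descends to $\bar X$, and it extends to the universal polarized deformation of $\bar X$ (Proposition~2.1 and Corollary~2.2 there).
\end{itemize}

For $E\in X_0$ and $F\in Y_0$, we have $\Hom(E,F)=0$, hence $\Ext^2(F,E)=0$. So $\RHom(F,E)$ is represented locally on $X_0\times Y_0$ by a square matrix. Its determinant is a section $\theta_0$ of $h_X\boxtimes h_Y$.

\begin{lemm}\label{lemm:point}
There is a point $\xi\in\Fix(\tau)\smallsetminus\Delta$, and there are points $F_0,\dots,F_n\in Y_0$, such that:
\begin{enumerate}
\item[\rm(i)] $\theta_0(\xi,F_0)\neq0$, and the functions $\theta_0(\cdot,F_j)/\theta_0(\cdot,F_0)$, for $1\le j\le n$, are local coordinates on $\Fix(\tau)$ at $\xi$;
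\item[\rm(ii)] $\theta_0(\xi,\cdot)$ vanishes at $F_1$, with nonzero differential.
\end{enumerate}
\end{lemm}

\begin{proof}
Let $C\in|H|$ be general. The fixed points of $\tau$ in $\pi^{-1}(C)$ form an orbit of the group of $2$-torsion points. The divisor $\Delta$ cuts out on this fiber once or twice the principal polarization. A nonzero section of twice a principal polarization cannot vanish on such an orbit, because the linear system has no base points and is irreducible under the Heisenberg group. So some fixed point $\xi$ over $C$ lies outside $\Delta$. The map $\Fix(\tau)\to|H|$ is \'etale at $\xi$.

For $z\in S$, let $F_z\in Y_0$ be the kernel of a surjection $A\to\cO_z\oplus\cO_{z'}$ in the first case, with $z'\notin C$ fixed, and of a surjection $A\to\cO_z$ in the second. For $E$ near $\xi$, we have $\RHom(A,E)=0$, hence $\RHom(F_z,E)=\RHom(\cO_z,E)[1]$. This is the $1\times1$ matrix $s_E(z)$, where $s_E$ is an equation of the support of $E$. Thus $\theta_0(E,F_z)$ is $s_E(z)$ times a unit. Take $F_j=F_{z_j}$, with $z_0\notin C$ and $z_1,\dots,z_n\in C$ general.
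\end{proof}

\subsection{A noncommutative deformation}
Let $R=\C[[\hbar]]$. We use deformations of the structure sheaf of a complex manifold $P$ as an algebroid, as in \cite{KS12}. We recall the standard facts that we need.
\begin{itemize}
\item The obstruction to extending such a deformation by one order in $\hbar$ lies in $\HH^3(P)$. The extensions are permuted transitively by
$$\HH^2(P)=H^2(\cO_P)\oplus H^1(T_P)\oplus H^0(\textstyle\bigwedge^2T_P),$$
whose first two summands deform the gerbe and the complex structure \cite{BGNT07}.
\item The obstruction to lifting a flat deformation of a coherent sheaf $\cU$ by one order lies in $\Ext^2(\cU,\cU)$. Changing the extension of the algebroid by $\kappa$ changes it by $\kappa\ct\exp(\at\cU)$, where $\at$ is the Atiyah class \cite{Low08,Tod09}.
\item Relative $\RHom$ complexes along a compact factor are coherent and satisfy Serre duality with respect to a dualizing bimodule \cite[Chapter~3]{KS12}.
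\end{itemize}

Let $\cE$ and $\cF$ be the (twisted) universal sheaves on $S\times X_0$ and $S\times Y_0$.

\begin{prop}\label{prop:nc}
There are an algebroid deformation $\cA$ of $\cO_S$ and commutative formal deformations $\widehat X,\widehat Y$ of $X_0,Y_0$ over $R$ such that $\cE$ and $\cF$ lift to flat families of $\cA$-modules, twisted by gerbes on $\widehat X$ and $\widehat Y$. For $M=X_0$ and for $M=Y_0$, some class in $\NS(M)$ does not remain of Hodge type to first order.
\end{prop}

\begin{proof}
Let $(M,\cU)$ be $(X_0,\cE)$ or $(Y_0,\cF)$, and suppose that everything is constructed to some order. The algebroid, the manifold $M$ and its gerbe extend to the next order, because $\HH^3(S)=0$, deformations of $M$ are unobstructed, and $H^3(\cO_M)=0$. Let $o\in\Ext^2(\cU,\cU)$ be the obstruction to lifting $\cU$.

The relative Ext sheaves of $\cU$ over $M$ are $\cO_M$, $T_M$ and $\cO_M$. By the Leray spectral sequence, the sequence
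$$
H^2(\cO_M)\oplus H^1(T_M)\longrightarrow\Ext^2(\cU,\cU)\longrightarrow H^0(M,\cO_M)=\C
$$
is exact. If the image of $o$ in $\C$ is zero, we can therefore remove $o$ by changing the extensions of $M$ and of its gerbe.

Changing the extension of $\cA$ by $\kappa=(b,\nu,\varpi)\in\HH^2(S)$ changes this image by
\begin{equation}\label{eq:ob}
\kappa\ct\ch(U)=b\rk(U)+\nu\ct c_1(U)+\varpi\ct\ch_2(U)\in H^2(\cO_S),
\end{equation}
where $U$ is any sheaf in $M$. Sheaves in $X_0$ have rank $0$ and $c_1\neq0$, while sheaves in $Y_0$ have positive rank. So for any $\varpi$, we can choose $\nu$ and then $b$ to remove both obstructions. This gives the deformations. At first order, we take $\varpi\ne0$.

Let $\kappa_M\in H^1(T_M)$ be the Kodaira--Spencer class. Compose the vanishing first-order obstruction with $\at\cU$, take the trace, and keep the K\"unneth component in $H^2(\cO_S)\otimes H^1(\Omega^1_M)$. We obtain
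$$
\kappa_M\ct\ch_2(\cU)+b\ch_1(\cU)+\nu\ct\ch_2(\cU)+\varpi\ct\ch_3(\cU)=0
$$
in that component. The first term is a nonzero multiple of $\kappa_M\ct\sigma_M$. The sum of the others is the image under the Mukai map of a vector $u$, which represents the linear form \eqref{eq:ob} through the Mukai pairing. Since \eqref{eq:ob} vanishes, $u$ is orthogonal to the Mukai vector of $M$. Since $\varpi\neq0$, it has nonzero rank. But $\NS(M)^\perp$ corresponds under the Mukai isomorphism to $H^2(S)_{\mathrm{prim}}$, whose vectors have rank $0$. Hence $\kappa_M\ct\sigma_M\notin\NS(M)^\perp$, which is the last assertion.
\end{proof}

The dualizing bimodule of $\cA$ is a deformation of the diagonal bimodule $\cO_S$. Since $\HH^1(S)=0$, it is isomorphic to $\cA$. Serre duality therefore gives traces on $\Ext^2$, additive in extensions, and Mukai's formula $(a,b)\mapsto\Tr(a\circ b)$ defines relative symplectic forms $\sigma_X$ and $\sigma_Y$ on $\widehat X$ and $\widehat Y$. We set $\omega=\sigma_X+\sigma_Y$.

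The complex $\RHom(\cF,\cE)$ also deforms. It has rank $0$, so its determinant is untwisted. Thus $h_X$, $h_Y$ and $\theta_0$ extend over $R$. We call $\theta$ the extended section.

\subsection{The generic fiber}
Let $K=\C((\hbar))$, and identify its algebraic closure with $\C$ over $\Bbbk$.

\begin{lemm}\label{lemm:generic}
The rigid-analytic generic fibers of $\widehat X$ and $\widehat Y$ are projective. They define generic polarized manifolds $(X,h_X)$ and $(Y,h_Y)$.
\end{lemm}

\begin{proof}
Let $(M,h)$ be $(X_0,h_X)$ or $(Y_0,h_Y)$. Let $B=\Def(M,h)$, and let $B_0\subset B$ be the hypersurface on which the whole rank-two lattice $\NS(M)$ remains algebraic. Our deformation is induced by a formal arc in $B$, which is transverse to $B_0$ by Proposition~\ref{prop:nc}.

The walls of the K\"ahler cone are defined by classes of bounded square \cite{BHT15}. After shrinking $B$, any wall that prevents $h$ from being ample on a fiber is therefore defined by a negative class in $\NS(M)$. So $h$ is ample on all fibers over $B\smallsetminus B_0$, and finitely many sections of a power of $h$ on the Kuranishi family embed all these fibers. An equation of $B_0$ pulls back to $\hbar$ times a unit, so the same sections embed the generic fiber. It is projective by rigid GAGA.

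The arc defines an $R$-point of the algebraic period space. Since $S$ is very general, its closed point is generic over $\Bbbk$ in a Heegner divisor. Its generic point lies outside this divisor, and is therefore generic over $\Bbbk$ in the period space.
\end{proof}

\begin{lemm}\label{lemm:b}
The section $\theta$ on $X\times Y$ satisfies hypothesis {\rm(b)} of Theorem~\ref{thm:grow}, and its zero divisor $\Theta$ is integral.
\end{lemm}

\begin{proof}
Let $\cX\to\Def(X_0,h_X)$ be the Kuranishi family. Since $h_X$ is big and nef on a birational model, $h^0(X_0,mh_X)=\chi(X_0,mh_X)$ for all $m>0$. So these dimensions are constant in the family. The relative Proj of the section ring is then a polarized deformation $\bar\cX$ of $\bar X$, and it carries an involution extending $\tau$. Pulling back along our arc gives an antisymplectic involution of $X$.

The divisor $\Delta$ is $\pi$-ample, so a multiple of $h_X$ is the sum of an ample class and a multiple of $\Delta$. Hence $X_0\smallsetminus\Delta\to\bar X$ is an open immersion, and $\cX\dashrightarrow\bar\cX$ is a local isomorphism at the point $\xi$ of Lemma~\ref{lemm:point}. The fixed locus is thus smooth over $R$ at $\xi$.

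Lift $\xi$ to an $R$-point $w$ of the fixed locus, and lift the $F_j$ to $R$-points $y_j$ of $\widehat Y$. Let $W\subset X$ be the fixed component through $w$. It is Lagrangian. By Lemma~\ref{lemm:point}(i), we have $\theta(w,y_0)\neq0$, and the functions $\theta(\cdot,y_j)/\theta(\cdot,y_0)$ are local coordinates on $W$ at $w$. This proves (b).

The classes $h_X$ and $h_Y$ generate the Picard groups. If $\Theta$ were not integral, $\theta$ would be a product of sections on $X$ and on $Y$, and $\vartheta$ would be constant.
\end{proof}

\subsection{The characteristic foliation}
A general point of $\Theta$ determines an extension of $E$ by $F$. The leaves turn out to be the curves along which the middle term stays the same.

\begin{prop}\label{prop:a}
The divisor $\Theta$ satisfies hypothesis {\rm(a)} of Theorem~\ref{thm:grow}.
\end{prop}

\begin{proof}
The relative complex $\RHom(\cE,\cF)$ has amplitude $[1,2]$. So there is a formal scheme $\widehat\Gamma$, proper over $\widehat X\times_R\widehat Y$, that parametrizes nonsplit extensions of $\cA$-modules
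$$
0\longrightarrow F\longrightarrow G\longrightarrow E\longrightarrow0
$$
up to scalars. Let $\widehat\cZ\subset\widehat\Gamma\times_R\widehat\Gamma$ be the closed determinantal subscheme where $\Hom(G,G')\neq0$. We describe it near one point of the special fiber.

Take $(E,F)=(\xi,F_1)$ as in Lemma~\ref{lemm:point}(ii). Since $d\theta_0\ne0$, the spaces $\Hom(F,E)$ and $\Ext^1(E,F)$ are lines, spanned by $\alpha$ and $\eta$. Let $g\in\widehat\Gamma$ be the corresponding point. Near $g$, the scheme $\widehat\Gamma$ is the smooth divisor $\{\theta=0\}$, of relative dimension $2n+3$.

The differential of $\theta_0$ along $Y_0$ is proportional to $b\mapsto\Tr(\eta\circ\alpha\circ b)$. Hence $\eta\circ\alpha\neq0$, so $\alpha$ does not lift to $G$ and $\Hom(F,G)=\C$. We also have $\Hom(E,G)=0$, since the extension is nonsplit. Thus $G$ is simple, and
$$\dim\Ext^1(G,G)=(v+e)^2+2=2n+2.$$

Let $\Def(G)$ be the deformation space of $G$ as an $\cA$-module. It is a closed subscheme of a formal disc of relative dimension $2n+2$ over $R$, and the germ of $\widehat\Gamma$ at $g$ maps to it. On the special fiber, a tangent vector in the kernel of this map deforms $F$ inside the fixed sheaf $G$, so it comes from $\Hom(F,E)=\C$. By a dimension count, the map to the disc is smooth of relative dimension $1$. In particular, $\Def(G)$ is the whole disc.

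Since $G$ is simple, the germ of $\widehat\cZ$ at $(g,g)$ is $\widehat\Gamma\times_{\Def(G)}\widehat\Gamma$. It contains the diagonal, and both projections are smooth of relative dimension $1$. By additivity of the trace, the Mukai form of $\Def(G)$ pulls back to $\omega$ on $\widehat\Gamma$. So the two pullbacks of $\omega$ agree on this germ.

Now pass to generic fibers. Let $\cZ\subset\Theta\times\Theta$ be the image of the irreducible component that contains this germ. It is algebraic by properness and rigid GAGA, and the two pullbacks of $\omega$ agree on it. At some point of the diagonal, it has a smooth branch containing the diagonal, whose two projections to $\Theta$ are submersions with one-dimensional fibers.

If a tangent vector to this branch is killed by the first projection, its second projection lies in the kernel of $\omega|_\Theta$. The branch is therefore the germ of $\{(p,\Phi_t(p))\}$. The smooth locus of $\Theta$ is connected, so by analytic continuation $\cZ$ contains the corresponding germ at every smooth point.
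\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
By Lemmas~\ref{lemm:generic} and~\ref{lemm:b} and Proposition~\ref{prop:a}, Theorem~\ref{thm:grow} applies to a generic member of each family. We conclude with Lemma~\ref{lemm:spec}.
\end{proof}

\section{The Gushel--Mukai series}\label{sec:GM}

Let $V$ be a very general Gushel--Mukai fourfold and let $\cK\subset D^b(V)$ be its Kuznetsov component, a K3 category. Its algebraic Mukai lattice is $\langle2\rangle\oplus\langle2\rangle$. We identify this lattice with $\Z[i]$, so that $(w,w')=2\operatorname{Re}(w\bar w')$.

We use the following results of \cite{PPZ22}, which build on \cite{BL+21}. The category $\cK$ has a stability condition, whose central charge we may normalize to be $w\mapsto w$. Stable objects of class $w$ and fixed phase form a smooth symplectic algebraic space $M(w)$ of dimension $2d(w)$, where $d(w)=|w|^2+1$. If $w$ is primitive, $M(w)$ is a nonempty connected projective manifold of K$3^{[d(w)]}$-type. It deforms, together with the embedding of $H^2(M(w),\Z)=w^\perp$ in the Mukai lattice, to a moduli space on a K3 surface.

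\subsection{Extensions of stable objects}
A family of objects of $\cK$ over a smooth variety $T$ defines a $2$-form $\sigma_T$, the component of $\ch_3$ in $H^0(T,\Omega_T^2)\otimes H^{1,3}(V)$. It is additive in exact triangles. Since $H^{1,3}(V)=\HH_{-2}(\cK)$ is the line in which the trace takes values, it is the Mukai form up to a nonzero constant (see \cite{KM09}).

Suppose that the general object of a family has class $w$, and that its stable factors have classes $g_1,\dots,g_r$. After a generically finite base change, these factors form families, so $\sigma_T$ has rank at most
\begin{equation}\label{eq:rank}
2\sum_j d(g_j)=2\Bigl(d(w)+r-1-\sum_{j<l}(g_j,g_l)\Bigr).
\end{equation}
All pairings are even. Suppose that they are nonnegative, and that the pairs with $(g_j,g_l)>0$ form a connected graph on $r\ge2$ vertices. Then \eqref{eq:rank} is less than $2d(w)$.

As a first consequence, $M(kw_0)$ is nonempty for $w_0$ primitive and all $k\ge1$. Indeed, by induction we can form a nonsplit extension of nonisomorphic stable objects of classes $w_0$ and $(k-1)w_0$. It is simple and semistable. Its deformation space is symplectic of dimension $2d(kw_0)$, so its general deformation is stable.

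\begin{prop}\label{prop:tri}
Let $w_1,w_2\in\Z[i]$ be nonzero and orthogonal, and let $M_j$ be an irreducible component of $M(w_j)$. There are a component $M_3$ of $M(w_1+w_2)$ and a subvariety $\Gamma\subset M_1\times M_2\times M_3$ as in Corollary~\ref{coro:three}.
\end{prop}

\begin{proof}
Set $d_j=d(w_j)$ and $d_3=d(w_1+w_2)=d_1+d_2-1$. We may assume that the objects $F\in M_1$ and $E\in M_2$ have phases $\phi$ and $\phi+\frac12$. Then $\RHom(F,E)$ has amplitude $[0,1]$ and rank $0$. Every component of its support $\Theta\subset M_1\times M_2$ has codimension at most $1$.

We claim that some component $\Theta'$ dominates both factors. Otherwise the complex vanishes on a product $U_1\times U_2$ of dense open subsets. Choose surfaces mapping to $U_j$ that carry families of objects and on which the symplectic form is nonzero. Extend these families to perfect complexes on $T_j\times V$, where $T_j$ is a smooth projective model. The resulting $\RHom$ complex on $T_1\times T_2$ is supported on $(C_1\times T_2)\cup(T_1\times C_2)$ for some curves $C_j$. So its $\ch_2$ has no component in $H^{2,0}(T_1)\otimes H^{0,2}(T_2)$. By Grothendieck--Riemann--Roch, this component comes from the pairing between $H^{1,3}(V)$ and $H^{3,1}(V)$, and is a nonzero multiple of $\sigma_{T_1}\otimes\bar\sigma_{T_2}$. This contradiction proves the claim.

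Over a dense open subset of $\Theta'$, choose nonsplit extensions $F\to G\to E$. The $2$-form of the family of objects $G$ is $\sigma_{M_1}+\sigma_{M_2}$, which has rank at least $2d_3$ on $\Theta'$.

The stable factors of $G$ have phases in $[\phi,\phi+\frac12]$. Their classes pair nonnegatively, and a pairing is zero only between the two extreme phases. If all factors had extreme phase, $G$ would have a semistable subobject of class $w_2$. It would map isomorphically to $E$ and split the extension. So the graph of positive pairings is connected, and \eqref{eq:rank} shows that the general $G$ is stable.

We obtain a rational map $\Theta'\dashrightarrow M(w_1+w_2)$ along which the symplectic form pulls back with rank $2d_3$. Hence it dominates a component $M_3$, and $\Theta'$ is a divisor. Its graph has dimension $2d_1+2d_2-1=d_1+d_2+d_3$, and we take it as $\Gamma$.
\end{proof}

\subsection{Induction on Gaussian integers}

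\begin{proof}[Proof of Theorem~\ref{thm:GM}]
Call $w\in\Z[i]\smallsetminus\{0\}$ \emph{good} if some component of $M(w)$ is surface decomposable. For $w_1\perp w_2$ nonzero, Proposition~\ref{prop:tri} and Corollary~\ref{coro:three} give two rules.
\begin{enumerate}
\item If $w_1$ and $w_2$ are good, so is $w_1+w_2$.
\item If $w_1+w_2$ is primitive and good, and $w_2$ is good, then $w_1$ is good.
\end{enumerate}
The second rule uses that $M(w_1+w_2)$ is irreducible and that $M(w_1)$ is nonempty.

We show by induction on $N\ge1$ that $\pm N$ and $\pm Ni$ are good. For $N=1$, the moduli spaces are fourfolds with a polarization of square $2$, and Theorem~\ref{thm:two} applies. Let $N\ge2$. By induction and (1), every nonzero $a+bi$ with $|a|,|b|<N$ is good.

If $N=2m$, then $N=m(1+i)+m(1-i)$ is good by (1). If $N=2m+1$, then
$$
(2m+i)+(1-2mi)=N+(1-2m)i
$$
is good by (1), and it is primitive. Since $(1-2m)i$ is good, so is $N$, by (2). The same argument applies after multiplication by a unit. This completes the induction, and by (1) every nonzero $w$ is good.

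By Lemma~\ref{lemm:spec}, we may assume that $(X,h)$ is very general. The primitive embedding of $\langle2\rangle\oplus\langle2\rangle$ in the Mukai lattice is unique up to isometry, and the period map of Gushel--Mukai fourfolds is dominant \cite{DIM15}. So $\widetilde\Lambda_X$ is Hodge isometric to the Mukai lattice of some $\cK$ as above. If $w$ is the image of $v$, the Torelli theorem \cite[Corollary~9.9]{Mar11} shows that $X$ is birational to $M(w)$.
\end{proof}

\section{Antisymplectic involutions}\label{sec:inv}

It remains to show that the two series, together with moduli spaces on twisted K3 surfaces, account for all antisymplectic involutions.

\begin{lemm}\label{lemm:lattice}
Let $X$ be of K$3^{[n]}$-type, with an antisymplectic involution $\iota$. Then $X$ satisfies the hypothesis of Theorem~\ref{thm:two} or of Theorem~\ref{thm:GM}, or $\widetilde\Lambda_X$ contains a nonzero isotropic algebraic vector.
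\end{lemm}

\begin{proof}
The invariant part of $H^2(X,\R)$ has type $(1,1)$ and contains a K\"ahler class. So $X$ is projective, and the invariant lattice has signature $(1,r-1)$ for some $r$. The monodromy operator $\iota^*$ extends to an involution of $\widetilde\Lambda_X$ with $v\mapsto\pm v$ \cite[Section~9]{Mar11}. Its invariant lattice $\Lambda^+$ is algebraic, even and $2$-elementary, of signature $(1,r-1)$ or $(2,r-1)$.

If $r=1$, then $\Lambda^+$ is $\langle2\rangle$ or $\langle2\rangle\oplus\langle2\rangle$, and we are in one of the first two cases.

If $r\ge2$, then $\Lambda^+$ is indefinite, and we show that it is isotropic. In rank $2$, its determinant is $-1$ or $-4$, which suffices. In higher rank, it is isotropic over $\R$ and over $\Q_p$ for $p$ odd, so only $\Q_2$ remains. Rank $3$ follows from Hilbert reciprocity, and rank at least $5$ is automatic. In rank $4$, anisotropy over $\Q_2$ would make the determinant $\pm2^a$ a square in $\Q_2$, hence in $\Q$. The number of anisotropic places would then be even, a contradiction.
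\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorems~\ref{thm:two} and~\ref{thm:GM} and Lemma~\ref{lemm:lattice}, we may assume that $\widetilde\Lambda_X$ contains a nonzero isotropic algebraic vector. It is then the Mukai lattice of a twisted K3 surface $(S,\alpha)$, and $X$ is birational to a moduli space $M$ of stable objects on $(S,\alpha)$ (see \cite[Sections~2 and~4]{Huy17} and \cite[Corollary~9.9]{Mar11}).

By \cite[Theorem~1.1]{CLZZ24}, for every $E\in M$, the class $c_2(E)$ is the sum of an effective $0$-cycle of degree $n$ and a $0$-cycle independent of $E$. This relation holds on a countable union of subvarieties of $M\times S^n$, one of which dominates $M$. On that subvariety, Mumford's theorem shows that $\sigma_M$ is a multiple of the sum of the $n$ pullbacks of $\sigma_S$. Hence $\sigma_M$ has length at most $n$.
\end{proof}

\end{document}
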